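\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lipschitz quotients of reflexive spaces]{Trees of ordinal height and Lipschitz quotients of reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

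\begin{abstract}
We prove that a Lipschitz quotient of a reflexive Banach space is reflexive. The proof rests on a characterization of reflexivity by weighted trees of countable ordinal height. The same trees show that a separable Banach space contains a bi-Lipschitz copy of every separable $\R$-tree if and only if its bidual is not separable. We also remove the reflexivity assumption from the theorem of Baudier, Kalton and Lancien on the countably branching hyperbolic tree and the Szlenk index.
\end{abstract}

\maketitle

\section{Introduction}

A recurring task in the non-linear theory of Banach spaces is to decide which linear properties survive a given kind of non-linear map. The maps studied here are mainly the Lipschitz quotient maps of Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}. These authors proved that super-reflexivity passes to uniform quotients and that the Asplund property passes to Lipschitz quotients. Dutrieux \cite{Dutrieux} later quantified the second result. Reflexivity lies between these two properties and, to our knowledge, its stability under Lipschitz quotients has remained open.

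The problem cannot be decided at large distances, since a reflexive space may be uniformly homeomorphic to a non-reflexive one \cite{Ribe}. Linearization meets several obstacles. The target is not known in advance to have the Radon--Nikod\'ym property, a G\^ateaux derivative of a Lipschitz quotient map need not be onto \cite{BJLPS}, and a Lipschitz quotient of a separable space need not be a linear quotient of it \cite{JLPS}. Beyond super-reflexivity, the closest positive results that we know assume that the domain has Rolewicz's property $(\beta)$ \cite{LR,DKR}.

Our approach comes from a recent paper of Basset, Lancien and Proch\'azka \cite{BLP}. They work with diamond graphs of ordinal height, obtained by substituting a graph into itself transfinitely many times. They ask for distance estimates only on certain active pairs, a device due to Ostrovskii \cite{Ostrovskii}. A boundedness argument in the manner of Bourgain \cite{Bourgain80} then shows that a separable space admitting embeddings of all countable heights contains an infinite linear configuration. Diamonds contain cycles, and a cycle need not lift through a quotient map. We therefore carry out this scheme with trees. In Section \ref{s:trees} we build weighted trees $T_\alpha$, $\alpha<\omega_1$, inside a single countable tree $T_\infty$, and we define their active pairs and sub-Lipschitz embeddings. Our main results are the following.

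\begin{theorem}\label{t:A}
Let $X$ and $Y$ be Banach spaces, and assume that $Y$ is a Lipschitz quotient of a subset of $X$.
\begin{enumerate}
\item If $X$ is reflexive, then $Y$ is reflexive.
\item If $X$ and $X^*$ are Asplund spaces, then so are $Y$ and $Y^*$.
\end{enumerate}
\end{theorem}

It is deduced in Section \ref{s:quotients} from two metric characterizations, proved in Sections \ref{s:meanvalue} and \ref{s:embedding}.

\begin{theorem}\label{t:B}
Let $X$ be a Banach space.
\begin{enumerate}
\item $X$ is non-reflexive if and only if $T_\infty$ sub-Lipschitz embeds into $X$.
\item One of $X$ and $X^*$ fails to be Asplund if and only if $T_\infty$ bi-Lipschitz embeds into $X$, if and only if every separable $\R$-tree bi-Lipschitz embeds into $X$.
\item If $X$ is separable, then in (1) and (2) one may replace ``$T_\infty$'' by ``every $T_\alpha$, $\alpha<\omega_1$''. In this case the conditions in (2) say that $X^{**}$ is not separable.
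\end{enumerate}
\end{theorem}

Ostrovskii \cite{Ostrovskii} already characterized reflexivity by means of active pairs, taken in $\ell_1$. What is new in (1) is that the test space is a tree, so that it can be lifted. Item (2) continues a line that starts with Bourgain's characterization of super-reflexivity by dyadic trees \cite{Bourgain86}. The next step was taken by Baudier, Kalton and Lancien \cite{BKL}. They showed that the countably branching hyperbolic tree $H_\infty$ embeds into $X$ as soon as the Szlenk index of $X$ or of $X^*$ exceeds $\omega$, and they proved the converse for reflexive $X$. Perreau \cite{Perreau} extended the converse to quasi-reflexive spaces. We know of no earlier answer in the general case, which we settle in Section \ref{s:hyperbolic}.

\begin{theorem}\label{t:C}
Let $X$ be a Banach space.
\begin{enumerate}
\item $H_\infty$ bi-Lipschitz embeds into $X$ if and only if $Sz(X)>\omega$ or $Sz(X^*)>\omega$.
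\item Assume that $Sz(X)\le\omega$ and $Sz(X^*)\le\omega$. If a Banach space $Y$ coarse Lipschitz embeds into $X$, or is a uniform quotient of $X$, then $Sz(Y)\le\omega$ and $Sz(Y^*)\le\omega$.
\end{enumerate}
\end{theorem}

The main tool is a mean value inequality for Lipschitz maps on trees of large ordinal height (Proposition \ref{p:MV}). It replaces both differentiation and the uniform moduli that are available under property $(\beta)$.

\section{Asplund spaces, slices and the Szlenk index}\label{s:prelim}

Banach spaces are real, $B_X$ is the closed unit ball of $X$, and $\N=\{1,2,\dots\}$. We write $s\preceq t$ when the finite sequence $s$ is an initial segment of $t$, and $s\wedge t$ for the longest common initial segment of $s$ and $t$. A map $f$ from a metric space $(M,d)$ into $X$ is a \emph{bi-Lipschitz embedding} if there are $A,B>0$ such that
\begin{equation}\label{e:bilip}
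A\,d(a,b)\le\|f(a)-f(b)\|\le B\,d(a,b)
\end{equation}
for all $a,b\in M$. Unless stated otherwise, limits in a dual space are weak$^*$ limits.

A Banach space is \emph{Asplund} if each of its separable subspaces has a separable dual. This property passes to subspaces and quotients. If $E$ is a subspace of $X$, then $E^*$ is a quotient of $X^*$, which gives the next fact.

\begin{lemma}\label{l:bidual}
If $X$ and $X^*$ are Asplund, then every separable subspace of $X$ has a separable bidual. A separable space $X$ has a separable bidual if and only if $X$ and $X^*$ are Asplund.
\end{lemma}

The following lemma will be our boundedness principle.

\begin{lemma}\label{l:stab}
Let $E$ be a Banach space with separable dual, and let $(K_\alpha)_{\alpha<\omega_1}$ be a decreasing family of non-empty weak$^*$-compact convex subsets of $E^*$.
\begin{enumerate}
\item For all large enough $\alpha<\omega_1$, $K_\alpha$ is equal to a fixed set $K$.
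\item $K$ is the weak$^*$-closed convex hull of the points $\xi_0\in K$ with the following property: for every $\delta>0$ there is $e\in E$ such that
\begin{equation}\label{e:expose}
\|\xi-\xi_0\|\le\delta+\langle \xi_0-\xi,e\rangle\qquad\text{for all }\xi\in K.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because the weak$^*$ topology of $K_0$ has a countable base. Since $E$ is Asplund, $K$ is the weak$^*$-closed convex hull of its weak$^*$ strongly exposed points \cite{NP}. Let $\xi_0$ be such a point, exposed by $e_0\in E$. Choose $\eta>0$ so that $\xi\in K$ and $\langle\xi_0-\xi,e_0\rangle<\eta$ imply $\|\xi-\xi_0\|\le\delta$. Then $e=\eta^{-1}\diam(K)\,e_0$ satisfies \eqref{e:expose}.
\end{proof}

Our embeddings will be built from two classical theorems.

\begin{theorem}[James \cite{James}]\label{t:James}
If $X$ is not reflexive, there are $(x_n)\subset B_X$ and $(x_n^*)\subset B_{X^*}$ such that $x_n^*(x_m)=\frac12$ for $n\le m$ and $x_n^*(x_m)=0$ for $n>m$.
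\end{theorem}

\begin{theorem}[Stegall \cite{Stegall}]\label{t:Stegall}
If $E$ is not Asplund and $\eps>0$, there are $(e_s)_{s\in\N^{<\omega}}\subset 2B_E$ and $(e_t^*)_{t\in\N^{<\omega}}\subset B_{E^*}$ such that
\[
|e_t^*(e_s)-\one_{s\preceq t}|\le\eps\qquad\text{for all }s,t\in\N^{<\omega}.
\]
\end{theorem}

Stegall's theorem is stated for a separable space with non-separable dual. His vectors are indexed by the nodes of the dyadic tree, and his functionals by its infinite branches. To get the form above, extend the functionals to $E$. Then associate with $(n_1,\dots,n_k)$ the node $1^{n_1}0\cdots1^{n_k}0$ and the branch $1^{n_1}0\cdots1^{n_k}0111\cdots$.

Finally, we recall the Szlenk index. Let $K\subset E^*$ be weak$^*$-compact and $\eps>0$. Then $s_\eps(K)$ is the set of points of $K$ all of whose weak$^*$ neighborhoods meet $K$ in a set of diameter at least $\eps$. We iterate this derivation, taking intersections at limit ordinals. The index $Sz(E)$ is the least $\alpha$ such that $s_\eps^\alpha(B_{E^*})=\emptyset$ for all $\eps>0$, and $Sz(E)=\infty$ if there is no such ordinal. By compactness, $Sz(E)\le\omega$ means that for every $\eps>0$ there is $k\in\N$ with $s_\eps^k(B_{E^*})=\emptyset$.

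\section{Weighted trees of ordinal height and sub-Lipschitz embeddings}\label{s:trees}

\subsection{The trees}
Let $\Lambda$ be a non-empty countable set. A \emph{letter} is a pair $(\ell,\lambda)$, with a \emph{label} $\ell\in\Lambda$ and a \emph{length} $\lambda\in\Q\cap(0,1]$. We denote by $T_\infty(\Lambda)$ the set of finite words in these letters, including the empty word $\varnothing$. The length $|w|$ of a word is the sum of the lengths of its letters, and
\[
d(v,w)=|v|+|w|-2|v\wedge w|.
\]
This is the path metric of the tree in which each word is joined to each of its one-letter extensions by an edge as long as the added letter. Given words $w_1,\dots,w_k$ and $N\in\N$, we write $[w_1,\dots,w_k]_N$ for their concatenation with all lengths divided by $N$.

For $0<\alpha<\omega_1$ we fix a sequence $(\alpha[N])_{N\in\N}$ of ordinals smaller than $\alpha$. It is constantly equal to $\beta$ if $\alpha=\beta+1$, and it increases to $\alpha$ if $\alpha$ is a limit. In both cases, if $\gamma<\alpha$, then $\alpha[N]\ge\gamma$ for all large $N$.

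\begin{definition}
We define the sets of \emph{leaves} by $L_0(\Lambda)=\{(\ell,1):\ell\in\Lambda\}$ and
\[
L_\alpha(\Lambda)=\big\{[w_1,\dots,w_N]_N:\ N\in\N,\ w_1,\dots,w_N\in L_{\alpha[N]}(\Lambda)\big\},\qquad 0<\alpha<\omega_1.
\]
The tree $T_\alpha(\Lambda)\subset T_\infty(\Lambda)$ consists of all initial segments of elements of $L_\alpha(\Lambda)$. When $\Lambda=\N$, we simply write $L_\alpha$, $T_\alpha$ and $T_\infty$.
\end{definition}

All leaves have length $1$. As for the diamonds of \cite{BLP}, each tree is assembled from rescaled copies of earlier ones. The way in which lengths are distributed along a leaf is reminiscent of the repeated averages of Argyros, Mercourakis and Tsarpalias \cite{AMT}.

\begin{definition}
The \emph{active pairs} of $T_\infty$ are its edges and its \emph{ordered forks}. An ordered fork is a pair $\{p^\frown a,p^\frown b\}$ such that $|a|=|b|>0$ and every label in $a$ is smaller than every label in $b$. For $\alpha<\omega_1$ or $\alpha=\infty$, a map $f:T_\alpha\to X$ is a \emph{sub-Lipschitz embedding} if \eqref{e:bilip} holds, with some $A,B>0$, for all active pairs contained in $T_\alpha$.
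\end{definition}

Since edges are active, such a map is $B$-Lipschitz on all of $T_\alpha$.

\subsection{Limits along the leaves}
We fix a free ultrafilter $\U$ on $\N$. Let $\V$ be an ultrafilter on $\Lambda$. For a map $\Phi$ from $L_\alpha(\Lambda)$ into a compact Hausdorff space, we define inductively
\begin{align*}
\lim_{w\in L_0(\Lambda)}\Phi(w)&=\lim_{\ell,\V}\Phi((\ell,1)),\\
\lim_{w\in L_\alpha(\Lambda)}\Phi(w)&=\lim_{N,\U}\ \lim_{w_1\in L_{\alpha[N]}(\Lambda)}\cdots\lim_{w_N\in L_{\alpha[N]}(\Lambda)}\Phi([w_1,\dots,w_N]_N).
\end{align*}
This is the limit along an ultrafilter on $L_\alpha(\Lambda)$, and ``almost every leaf'' refers to that ultrafilter. For a tuple $u=(w_1,\dots,w_k)$ of leaves, $\lim_u$ stands for $\lim_{w_1}\cdots\lim_{w_k}$. If $f:T_\alpha(\Lambda)\to X$ is Lipschitz, we put
\[
m(f)=\lim_{w\in L_\alpha(\Lambda)}f(w)\in X^{**}.
\]

Only two cases will occur. The first is $\Lambda=\N$ with $\V=\U$. The second is $\Lambda=\N^2$, with $\V$ given by the iterated limit $\lim_{n,\U}\lim_{n',\U}$ over the label $(n,n')$. For $i=1,2$, let $\pi_i:T_\alpha(\N^2)\to T_\alpha$ replace each label by its $i$-th coordinate. These maps are $1$-Lipschitz. A word $w\in T_\alpha(\N^2)$ thus describes two paths $\pi_1w$ and $\pi_2w$ which advance together, much like the interlaced sequences of Kalton \cite{Kalton}.

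\begin{lemma}\label{l:limits}
Let $\alpha<\omega_1$.
\begin{enumerate}
\item For every $n\in\N$, almost every $w\in L_\alpha$ has all its labels larger than $n$.
\item Almost every $w\in L_\alpha(\N^2)$ satisfies $d(\pi_1w,\pi_2w)=2$.
\item For every map $\Phi$ from $L_\alpha$ into a compact Hausdorff space and $i=1,2$, we have $\lim_{w\in L_\alpha(\N^2)}\Phi(\pi_iw)=\lim_{w\in L_\alpha}\Phi(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The condition in (2) says that the first label of $w$ has distinct coordinates. All three statements are clear for $\alpha=0$. They pass from the ordinals $\alpha[N]$ to $\alpha$ by the inductive definition of the limit.
\end{proof}

\subsection{Blocks}
From now on, and until the end of Section \ref{s:meanvalue}, all maps on our trees vanish at $\varnothing$. Let $\alpha>0$ and let $f$ map $T_\alpha(\Lambda)$ into a Banach space. For $N\in\N$, $0\le k<N$ and $u\in L_{\alpha[N]}(\Lambda)^k$, the corresponding \emph{block} of $f$ is the map
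\[
f^{N,u}(w)=N\big(f([u,w]_N)-f([u]_N)\big),\qquad w\in T_{\alpha[N]}(\Lambda).
\]
The map $w\mapsto[u,w]_N$ divides distances by $N$ and, when $\Lambda=\N$, preserves active pairs. So blocks inherit the constants of a Lipschitz map, of a bi-Lipschitz embedding, or of a sub-Lipschitz embedding. Telescoping gives
\begin{equation}\label{e:telescope}
f([w_1,\dots,w_N]_N)=\frac1N\sum_{k=0}^{N-1}f^{N,(w_1,\dots,w_k)}(w_{k+1}).
\end{equation}

\begin{definition}
Let $\F=(\F_\alpha)_{\alpha<\omega_1}$, where $\F_\alpha$ is a possibly empty set of maps defined on $T_\alpha(\Lambda)$. We call the elements of $\F_\alpha$ the members of \emph{level} $\alpha$. The family $\F$ is \emph{hereditary} if $f^{N,u}\in\F_{\alpha[N]}$ for every block $f^{N,u}$ of every $f\in\F_\alpha$.
\end{definition}

\section{A mean value inequality on trees of large height}\label{s:meanvalue}

One may think of $m(g)$ as a weak derivative of $g$. The next statement says that a bound on the weak derivatives of all blocks gives a bound in norm on the increment of $g$, provided that the tree is high enough. We regard a pair $(g,h)$ as a map into $X\oplus\R$.

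\begin{proposition}\label{p:MV}
Let $X$ be a Banach space with separable dual and let $C\ge1$. Let $\G$ be a hereditary family of pairs $(g,h)$, where $g:T_\alpha(\Lambda)\to X$ and $h:T_\alpha(\Lambda)\to\R$ are $C$-Lipschitz. Assume that for some $\alpha_0<\omega_1$, all members of level at least $\alpha_0$ satisfy
\[
\|m(g)\|\le m(h).
\]
Then there is $\alpha_1<\omega_1$ such that all members of level $\alpha\ge\alpha_1$ satisfy
\[
\lim_{w\in L_\alpha(\Lambda)}\|g(w)\|\le m(h).
\]
\end{proposition}

\begin{proof}
We may assume that $\G$ has members of arbitrarily large countable level. A \emph{triple of level $\alpha$} is $\tau=(g,h,\psi)$, where $(g,h)\in\G_\alpha$ and $\psi:L_\alpha(\Lambda)\to B_{X^*}$ is any map. We set
\[
p_1(\tau)=\lim_w\psi(w),\qquad p_2(\tau)=\lim_w\big(\langle\psi(w),g(w)\rangle-h(w)\big).
\]
Then $p(\tau)=(p_1(\tau),p_2(\tau))$ lies in the subset $B_{X^*}\times[-2C,2C]$ of $X^*\oplus_\infty\R=(X\oplus_1\R)^*$. Let $K_\alpha$ be the weak$^*$-closed convex hull of the points $p(\tau)$, where $\tau$ has level at least $\alpha$. By Lemma \ref{l:stab}, there is $\alpha_1\ge\alpha_0$ such that $K_\alpha=K$ for all $\alpha\ge\alpha_1$. We shall prove that the second coordinate is non-positive on $K$. The proposition then follows by choosing $\psi(w)$ to norm $g(w)$.

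We first split a triple $\tau$ of level $\alpha>0$ into blocks. For $0\le k<N$ and $u\in L_{\alpha[N]}(\Lambda)^k$, let
\[
\psi^{N,u}(w)=\lim_{w_{k+2}}\cdots\lim_{w_N}\psi([u,w,w_{k+2},\dots,w_N]_N),\qquad w\in L_{\alpha[N]}(\Lambda),
\]
where no limit is taken if $k=N-1$. Then $\tau^{N,u}=(g^{N,u},h^{N,u},\psi^{N,u})$ is a triple of level $\alpha[N]$. By definition,
\begin{equation}\label{e:next}
\psi^{N,u}(w)=p_1(\tau^{N,(u,w)})\qquad\text{if }k\le N-2.
\end{equation}
For a bounded function $\Phi(N,u)$ with values in a dual space, put
\[
\mathbb A\,\Phi(N,u)=\lim_{N,\U}\frac1N\sum_{k=0}^{N-1}\ \lim_{u\in L_{\alpha[N]}(\Lambda)^k}\Phi(N,u).
\]
We claim that
\begin{equation}\label{e:average}
p(\tau)=\mathbb A\,p(\tau^{N,u}).
\end{equation}
For the first coordinate, $\lim_up_1(\tau^{N,u})=\lim_{w_1}\cdots\lim_{w_N}\psi([w_1,\dots,w_N]_N)$ for every $k$. For the second, expand $g$ and $h$ by \eqref{e:telescope}. In the $k$-th term, the vector $g^{N,u}(w_{k+1})$ belongs to $X$ and does not depend on $w_{k+2},\dots,w_N$. The limit over these variables therefore replaces $\psi$ by $\psi^{N,u}(w_{k+1})$, and the limit over $w_{k+1}$ then gives $p_2(\tau^{N,u})$. This proves \eqref{e:average}.

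Suppose now that the second coordinate takes a positive value on $K$. By Lemma \ref{l:stab}, there is a point $\xi_0=(\psi_0,c)\in K$ with $c>0$ which has the property stated there. Fix $\delta>0$ and let $e$ satisfy \eqref{e:expose}. Since $\xi_0\in K_{\alpha_1+1}$, there is a triple $\tau$ of level $\alpha>\alpha_1$ with $\langle\xi_0-p(\tau),e\rangle\le\delta$. In particular,
\begin{equation}\label{e:lower}
p_2(\tau)\ge c-2\delta.
\end{equation}
For large $N$ we have $\alpha[N]\ge\alpha_1$, so that $p(\tau^{N,u})\in K$ for all $u$. Put $\Delta(N,u)=\|p(\tau^{N,u})-\xi_0\|$. Then \eqref{e:expose} and \eqref{e:average} yield
\begin{equation}\label{e:close}
\mathbb A\,\Delta(N,u)\le\delta+\langle\xi_0-p(\tau),e\rangle\le2\delta.
\end{equation}
Let $N$ be large and $k\le N-2$. We have $\|g^{N,u}(w)\|\le C$ for every leaf $w$, so \eqref{e:next} gives
\[
p_2(\tau^{N,u})\le\langle m(g^{N,u}),\psi_0\rangle-m(h^{N,u})+C\lim_w\Delta(N,(u,w))\le C\lim_w\Delta(N,(u,w)).
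\]
The last inequality uses the hypothesis and $\|\psi_0\|\le1$. For $k=N-1$ we only use $p_2\le2C$. Summing over $k$, we get
\[
\frac1N\sum_{k=0}^{N-1}\lim_up_2(\tau^{N,u})\le\frac{2C}N+\frac CN\sum_{k=1}^{N-1}\lim_u\Delta(N,u).
\]
By \eqref{e:average} and \eqref{e:close}, $p_2(\tau)\le2C\delta$. Together with \eqref{e:lower}, this gives $c\le2(C+1)\delta$. As $\delta$ was arbitrary, we have a contradiction.
\end{proof}

A second use of Lemma \ref{l:stab}, this time in $X^{**}$, produces pairs to which the inequality applies.

\begin{proposition}\label{p:collapse}
Let $X$ be a Banach space with separable bidual and let $\eps>0$. Let $\F$ be a hereditary family of $1$-Lipschitz maps $T_\alpha\to X$, with members of arbitrarily large countable level.
\begin{enumerate}
\item There are $\alpha<\omega_1$, $f\in\F_\alpha$ and $a,b\in L_\alpha$ such that $d(a,b)=2$ and $\|f(a)-f(b)\|\le6\eps$.
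\item If $X$ is reflexive, we may also require that $\{a,b\}$ is an ordered fork.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_\alpha\subset B_{X^{**}}$ be the weak$^*$-closed convex hull of the points $m(f)$, where $f$ is a member of level at least $\alpha$. We apply Lemma \ref{l:stab} with $E=X^*$. It gives $\alpha_0<\omega_1$, a set $Z$ equal to $Z_\alpha$ for all $\alpha\ge\alpha_0$, a point $z\in Z$ and $\varphi\in X^*$ such that
\[
\|y-z\|\le\eps+\langle z-y,\varphi\rangle\qquad\text{for all }y\in Z.
\]
For a member $f$ of $\F$, define
\[
h_f(w)=\big(\eps+\langle z,\varphi\rangle\big)|w|-\varphi(f(w)).
\]
These functions are uniformly Lipschitz, and $(h_f)^{N,u}=h_{f^{N,u}}$. Moreover $m(h_f)=\eps+\langle z-m(f),\varphi\rangle$. Hence
\begin{equation}\label{e:hf}
\|m(f)-z\|\le m(h_f)\qquad\text{for all $f$ of level at least }\alpha_0.
\end{equation}
Since $z$ belongs to every $Z_\alpha$, we also know that
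\begin{equation}\label{e:good}
\text{there are members $f$ of arbitrarily large level with }m(h_f)\le2\eps.
\end{equation}

(1) Take $\Lambda=\N^2$, and let $\G_\alpha$ consist of the pairs
\[
\big(f\circ\pi_1-f'\circ\pi_2,\ h_f\circ\pi_1+h_{f'}\circ\pi_2\big),\qquad f,f'\in\F_\alpha.
\]
This family is hereditary, because $(f\circ\pi_i)^{N,u}=f^{N,\pi_iu}\circ\pi_i$. By Lemma \ref{l:limits}(3) and \eqref{e:hf}, it satisfies the hypothesis of Proposition \ref{p:MV}: for $\alpha\ge\alpha_0$ we have $\|m(f)-m(f')\|\le m(h_f)+m(h_{f'})$. Let $\alpha_1$ be given by that proposition. Choose $f$ as in \eqref{e:good}, of level $\alpha\ge\alpha_1$, and take $f'=f$. We obtain
\[
\lim_{w\in L_\alpha(\N^2)}\|f(\pi_1w)-f(\pi_2w)\|\le4\eps,
\]
and we conclude with Lemma \ref{l:limits}(2).

(2) Now $z\in X$. We take $\Lambda=\N$ and use the pairs $(g_f,h_f)$, where $g_f(w)=f(w)-|w|z$. They form a hereditary family, and \eqref{e:hf} is the hypothesis of Proposition \ref{p:MV}. With \eqref{e:good}, we find $\alpha$ and $f\in\F_\alpha$ such that $\lim_{w\in L_\alpha}\|f(w)-z\|\le2\eps$. Choose a leaf $a$ with $\|f(a)-z\|\le3\eps$. By Lemma \ref{l:limits}(1), there is a leaf $b$ with $\|f(b)-z\|\le3\eps$ whose labels all exceed those of $a$.
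\end{proof}

\section{Embedding weighted trees, reflexivity and separable biduals}\label{s:embedding}

We begin with the obstructions.

\begin{proposition}\label{p:obstruction}
Let $X$ be a separable Banach space.
\begin{enumerate}
\item If $X$ is reflexive, then some $T_\alpha$, $\alpha<\omega_1$, does not sub-Lipschitz embed into $X$.
\item If $X^{**}$ is separable, then some $T_\alpha$, $\alpha<\omega_1$, does not bi-Lipschitz embed into $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that every $T_\alpha$ has an embedding of the kind considered. After translating and rescaling, we may assume that these embeddings vanish at $\varnothing$ and satisfy \eqref{e:bilip} with $B=1$. Then one constant $A>0$ works for uncountably many $\alpha$. Let $\F_\alpha$ be the set of all embeddings of $T_\alpha$ of this kind which vanish at $\varnothing$ and have constants $A$ and $1$. This family is hereditary. Proposition \ref{p:collapse} gives $2A\le6\eps$ for every $\eps>0$, which is absurd.
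\end{proof}

We turn to the constructions. The first one is Bourgain's embedding \cite{Bourgain86}, with weights.

\begin{proposition}\label{p:James}
If $X$ is not reflexive, then $T_\infty$ sub-Lipschitz embeds into $X$.
\end{proposition}

\begin{proof}
With the sequences of Theorem \ref{t:James}, let $f((n_1,\lambda_1),\dots,(n_k,\lambda_k))=\sum_i\lambda_ix_{n_i}$. Since $\frac12\le\|x_n\|\le1$, both estimates hold on edges, and $f$ is $1$-Lipschitz. Let $\{p^\frown a,p^\frown b\}$ be an ordered fork, and let $n$ be the smallest label in $b$. Then
\[
x_n^*\big(f(p^\frown b)-f(p^\frown a)\big)=\tfrac12|b|=\tfrac14\,d(p^\frown a,p^\frown b).\qedhere
\]
\end{proof}

For bi-Lipschitz embeddings we need more functionals.

\begin{lemma}\label{l:systems}
Assume that $X$ or $X^*$ is not Asplund. Then there are $(x_s)_{s\in\N^{<\omega}}\subset2B_X$ and $(x_s^*)_{s\in\N^{<\omega}}\subset4B_{X^*}$ which satisfy one of the following conditions:
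\begin{enumerate}
\item[(A)] $|x_t^*(x_s)-\one_{s\preceq t}|\le\frac1{10}$ for all $s,t$;
\item[(B)] $|x_s^*(x_t)-\one_{s\preceq t}|\le\frac1{10}$ for all $s,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $X$ is not Asplund, then Theorem \ref{t:Stegall} gives (A). Assume that $X^*$ is not Asplund. That theorem, with $\eps=\frac1{30}$, provides $e_s\in2B_{X^*}$ and $e_t^*\in B_{X^{**}}$. Enumerate $\N^{<\omega}$ so that every sequence comes after its proper initial segments. Following this enumeration, we choose $\sigma(t),\sigma'(t)\in\N^{<\omega}$, $x_t^*$ and $x_t$.

At step $t$, let $r=\varnothing$ if $t=\varnothing$. Otherwise let $r=\sigma(t^-)$, where $t^-$ is the immediate predecessor of $t$. The functionals $e_{r^\frown n}$, $n\in\N$, are bounded. So $r$ has two distinct immediate successors $\sigma(t)$ and $\sigma'(t)$, not used at any earlier step, such that $x_t^*=e_{\sigma(t)}-e_{\sigma'(t)}$ has absolute value at most $\eps$ on all vectors $x_s$ chosen so far. By Goldstine's theorem, we then pick $x_t\in B_X$ with
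\[
|x_s^*(x_t)-e_{\sigma(t)}^*(x_s^*)|\le\eps
\]
for $s=t$ and for all $s$ enumerated before $t$.

The non-empty initial segments of $\sigma(t)$ are exactly the nodes $\sigma(s)$ with $s\preceq t$, and none of them is of the form $\sigma'(s)$. Thus $|e_{\sigma(t)}^*(x_s^*)-\one_{s\preceq t}|\le2\eps$, and (B) holds when $s$ is not enumerated after $t$. If $s$ is enumerated after $t$, then $s\not\preceq t$ and $|x_s^*(x_t)|\le\eps$.
\end{proof}

Recall that an \emph{$\R$-tree} is a metric space in which any two points $a,b$ are joined by a unique arc $[a,b]$, and this arc is isometric to an interval.

\begin{proposition}\label{p:Rtree}
If $X$ or $X^*$ is not Asplund, then every separable $\R$-tree $M$ bi-Lipschitz embeds into $X$, with distortion at most $80$.
\end{proposition}

\begin{proof}
Let $(a_n)_{n\ge0}$ be dense in $M$ and let $M_n=\bigcup_{i\le n}[a_0,a_i]$. It is enough to embed $M'=\bigcup_nM_n$. Put $I_0=\{a_0\}$ and $I_n=M_n\setminus M_{n-1}$ for $n\ge1$, and discard the empty sets. For $n\ge1$, the set $I_n$ is a half-open arc attached at a point of exactly one $I_j$ with $j<n$. We call $j$ the predecessor of $n$. This turns the set of indices into a rooted tree, which we identify with a subtree of $\N^{<\omega}$.

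For $a\in M'$, let $t(a)$ be the index with $a\in I_{t(a)}$, and let $\lambda_s(a)$ be the length of $[a_0,a]\cap I_s$. Then $\lambda_s(a)=0$ unless $s\preceq t(a)$, and $d(a,b)=\sum_s|\lambda_s(a)-\lambda_s(b)|$. With the vectors of Lemma \ref{l:systems}, we define the $2$-Lipschitz map
\[
f(a)=\sum_s\lambda_s(a)x_s.
\]
Fix $a,b\in M'$ and let $r=t(a)\wedge t(b)$. If $s\prec r$, then $[a_0,a]$ and $[a_0,b]$ leave $I_s$ at the same point, so that $\lambda_s(a)=\lambda_s(b)$. Therefore, with $c=\lambda_r(a)-\lambda_r(b)$,
\[
f(a)-f(b)=c\,x_r+\sum_{r\prec s\preceq t(a)}\lambda_s(a)x_s-\sum_{r\prec s\preceq t(b)}\lambda_s(b)x_s.
\]
Let $P$ and $Q$ be the totals of the coefficients $\lambda_s(a)$ and $\lambda_s(b)$ in these two sums, so that $d(a,b)=|c|+P+Q$.

We evaluate functionals at $f(a)-f(b)$, up to an error of $\frac1{10}d(a,b)$. In case (A), the functionals $x_r^*$, $x_{t(a)}^*$ and $x_{t(b)}^*$ give $c$, $c+P$ and $c-Q$. In case (B), $x_r^*$ gives $c+P-Q$. If $P>0$, the functional indexed by the successor of $r$ towards $t(a)$ gives $P$, and if $Q>0$ we get $-Q$ in the same way. In either case, one of the three numbers has absolute value at least $\frac15d(a,b)$. Hence $4\|f(a)-f(b)\|\ge\frac1{10}d(a,b)$.
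\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
The tree $T_\infty$ contains every $T_\alpha$, and filling in its edges produces a separable $\R$-tree. So Propositions \ref{p:James} and \ref{p:Rtree} provide all the required embeddings.

Conversely, the image of $T_\infty$ under any map into $X$ spans a separable subspace $E$. If $X$ is reflexive, then so is $E$. If $X$ and $X^*$ are Asplund, then $E^{**}$ is separable by Lemma \ref{l:bidual}. Proposition \ref{p:obstruction}, applied to $E$, completes the proof of (1) and (2). Applied to $X$ itself, and combined with Lemma \ref{l:bidual}, it gives (3).
\end{proof}

\begin{remark}
No single countable height would suffice: each $T_\alpha$ bi-Lipschitz embeds into a separable reflexive space.

First, $T_\alpha$ has no infinite branch. This is clear for $\alpha=0$. If $\alpha>0$ and a branch starts with a letter of length $\lambda$, then only the values $N\le1/\lambda$ occur among the leaves $[w_1,\dots,w_N]_N$ that extend this letter. An infinite branch of $T_\alpha$ would therefore yield one in some $T_{\alpha[N]}$.

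So we can define, by recursion from the leaves and as in Szlenk's construction \cite{Szlenk}, the separable reflexive spaces $E_w=\R e_w\oplus_1(\sum_vE_v)_{\ell_2}$, where $v$ runs over the immediate successors of $w$. Send $w\in T_\alpha$ to $\sum_{\varnothing\ne v\preceq w}\lambda(v)e_v\in E_\varnothing$, where $\lambda(v)$ is the length of the last letter of $v$. The images of $a$ and $b$ are at distance $\big((|a|-|a\wedge b|)^2+(|b|-|a\wedge b|)^2\big)^{1/2}$, so the distortion is at most $\sqrt2$.
\end{remark}

\section{Embedding countably branching hyperbolic trees and the Szlenk index}\label{s:hyperbolic}

Let $H_\infty$ be the set $\N^{<\omega}$ with its graph metric, and let $H_N$ be the subset of sequences with at most $N$ terms. The tree $T_1$ consists of rescaled copies of the trees $H_N$, glued at their roots. When $X$ and $X^*$ both have Szlenk index at most $\omega$, the argument of Section \ref{s:meanvalue} can already be run on these trees. The next lemma takes the place of Lemma \ref{l:stab}.

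\begin{lemma}\label{l:jumps}
Let $E$ be a Banach space with $s_\eps^k(B_{E^*})=\emptyset$. Let $I_1,\dots,I_n$ be sets, each equipped with an ultrafilter, and let $y_n:I_1\times\dots\times I_n\to B_{E^*}$. Define $y_{j-1}(t_1,\dots,t_{j-1})=\lim_{t_j}y_j(t_1,\dots,t_j)$ for $j=n,\dots,1$. Then
\[
\sum_{j=1}^n\lim_{t_1}\cdots\lim_{t_j}\|y_j-y_{j-1}\|\le n\eps+2k.
\]
\end{lemma}

\begin{proof}
Let $\delta_j\le2$ be the $j$-th term of the sum, and let $k_j$ be the number of $i>j$ with $\delta_i>\eps$. We show by downward induction that $y_j\in s_\eps^{k_j}(B_{E^*})$ for almost every $(t_1,\dots,t_j)$. This is clear for $j=n$. Assume it for $j$. Then, almost everywhere, $y_{j-1}$ is a weak$^*$ limit of points $y_j$ of the weak$^*$-closed set $s_\eps^{k_j}(B_{E^*})$, and so it belongs to this set. If $\delta_j>\eps$, these points are at distance more than $\eps$ from $y_{j-1}$, and thus $y_{j-1}\in s_\eps^{k_j+1}(B_{E^*})$. This completes the induction. It follows that $k_0<k$, which gives the estimate.
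\end{proof}

The decomposition into scales in the following proof goes back to \cite{BKL}. What removes the need for reflexivity is the comparison of two paths that advance together. It allows us to use the Szlenk index of $X$ only against vectors of $X$.

\begin{proposition}\label{p:finite}
Let $X$ be a Banach space, $\eps>0$ and $k\in\N$, with $s_\eps^k(B_{X^*})=\emptyset$ and $s_\eps^k(B_{X^{**}})=\emptyset$. Let $Q\ge2$ be an integer and $N=Q^Q$. If $f:H_N\to X$ satisfies \eqref{e:bilip} with constants $A$ and $B=1$, then
\[
A\le3\eta,\qquad\text{where }\eta=\eps+\frac{2k}Q.
\]
\end{proposition}

\begin{proof}
Limits over tuples of integers are iterated limits along $\U$, the first coordinate being the outermost. For $0\le i<j\le N$, let
\[
v_j^i(n_1,\dots,n_i)=\lim_{n_{i+1}}\cdots\lim_{n_j}\big(f(n_1,\dots,n_j)-f(n_1,\dots,n_{j-1})\big)\in B_{X^{**}}.
\]

\emph{Choice of a scale.} For $0\le l\le Q$, let $i(l,j)$ be the largest multiple of $Q^l$ that is smaller than $j$. Thus $0=i(Q,j)\le\dots\le i(0,j)=j-1$. We apply Lemma \ref{l:jumps} to $v_j^{j-1}$, with $E=X^*$ and the variables split into $Q$ consecutive, possibly empty, groups. This gives
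\[
\frac1Q\sum_{l=1}^Q\lim_{n_1}\cdots\lim_{n_N}\big\|v_j^{i(l-1,j)}-v_j^{i(l,j)}\big\|\le\eta\qquad\text{for every }j.
\]
Averaging over $j$, we find $l\ge1$ and a multiple $a$ of $Q^l$ such that the mean of the $l$-th terms over $a<j\le a+Q^l$ is at most $\eta$. For these $j$ we have $i(l,j)=a$. So there is $p=(n_1,\dots,n_a)\in\N^a$ such that
\begin{equation}\label{e:scale}
\frac1{Q^l}\sum_{j=a+1}^{a+Q^l}\lim_{n_{a+1}}\cdots\lim_{n_N}\big\|v_j^{i(l-1,j)}-v_j^a(p)\big\|\le2\eta.
\end{equation}
Put $b=Q^{l-1}$. For $1\le t\le Q$ and $s_1,\dots,s_t\in\N^b$, we write $ps_1\cdots s_t$ for the concatenation and set
\[
x_t=\frac1b\big(f(ps_1\cdots s_t)-f(ps_1\cdots s_{t-1})\big)\in B_X,\qquad y_t=\lim_{s_t}x_t,\qquad z_t=\lim_{s_1}\cdots\lim_{s_t}x_t.
\]
Over the range $a+(t-1)b<j\le a+tb$, the mean of the vectors $v_j^{i(l-1,j)}$ is $y_t$, and the mean of the vectors $v_j^a(p)$ is $z_t$. Hence \eqref{e:scale} implies
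\begin{equation}\label{e:yz}
\frac1Q\sum_{t=1}^Q\lim_{s_1}\cdots\lim_{s_{t-1}}\|y_t-z_t\|\le2\eta.
\end{equation}

\emph{Comparison of two paths.} Take a second set of variables $s_1',\dots,s_Q'\in\N^b$, with the corresponding vectors $x_t'$ and $y_t'$. We write $\operatorname{Lim}$ for $\lim_{s_1}\lim_{s_1'}\cdots\lim_{s_Q}\lim_{s_Q'}$. Choose $\psi_Q\in B_{X^*}$, depending on all the variables, which norms $f(ps_1\cdots s_Q)-f(ps_1'\cdots s_Q')$. Put $\psi_{t-1}=\lim_{s_t}\lim_{s_t'}\psi_t$. Almost everywhere, $s_1$ and $s_1'$ have different first terms, and then the two endpoints are at distance $2Qb$. Therefore
\[
2A\le\frac1Q\sum_{t=1}^Q\operatorname{Lim}\,\psi_Q(x_t-x_t')=\frac1Q\sum_{t=1}^Q\operatorname{Lim}\,\psi_t(x_t-x_t').
\]
The functional $\psi_{t-1}$ does not depend on $s_t$ and $s_t'$. Thus
\begin{align*}
\operatorname{Lim}\,\psi_t(x_t-x_t')&\le2\operatorname{Lim}\|\psi_t-\psi_{t-1}\|+\operatorname{Lim}\,\langle y_t-y_t',\psi_{t-1}\rangle\\
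&\le2\operatorname{Lim}\|\psi_t-\psi_{t-1}\|+2\operatorname{Lim}\|y_t-z_t\|.
\end{align*}
We now average over $t$. Lemma \ref{l:jumps} with $E=X$ bounds the first term, and \eqref{e:yz} bounds the second. We obtain $2A\le2\eta+4\eta$.
\end{proof}

\begin{corollary}\label{c:BKL}
For any Banach space $X$, the following are equivalent.
\begin{enumerate}
\item $Sz(X)>\omega$ or $Sz(X^*)>\omega$.
\item $H_\infty$ bi-Lipschitz embeds into $X$.
\item The trees $H_N$, $N\in\N$, embed into $X$ with uniformly bounded distortion.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is proved in \cite[Section 2]{BKL}, without any reflexivity assumption, and $(2)\Rightarrow(3)$ is clear. If (1) fails, then for every $\eps>0$ some $k$ satisfies the hypothesis of Proposition \ref{p:finite}. Letting $Q\to\infty$ and then $\eps\to0$, we see that (3) fails.
\end{proof}

This proves Theorem \ref{t:C}(1).

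\section{Applications to non-linear quotients}\label{s:quotients}

\subsection{Lifting trees}
Let $S$ be a non-empty subset of $X$. A Lipschitz map $F:S\to Y$ is a \emph{Lipschitz quotient map} if there is $C>0$ such that, for all $x\in S$ and $y\in Y$, some $x'\in S$ satisfies
\[
F(x')=y\qquad\text{and}\qquad\|x-x'\|\le C\|F(x)-y\|.
\]
We then say that $Y$ is a Lipschitz quotient of $S$. Trees can be lifted through such maps one edge at a time. This observation has been used many times, for instance in \cite{JLPS,LR,BZ}.

\begin{lemma}\label{l:lift}
Let $Y$ be a Lipschitz quotient of a subset of $X$. If $T_\infty$ sub-Lipschitz (resp.\ bi-Lipschitz) embeds into $Y$, then it sub-Lipschitz (resp.\ bi-Lipschitz) embeds into $X$.
\end{lemma}

\begin{proof}
Let $F$ and $C$ be as above, and let $g:T_\infty\to Y$ be the embedding, with upper constant $B$. Choose $f(\varnothing)\in F^{-1}(g(\varnothing))$. If $f(v)$ is defined and $w$ is an immediate successor of $v$, choose $f(w)\in F^{-1}(g(w))$ with $\|f(w)-f(v)\|\le CB\,d(v,w)$. Then $f$ is $CB$-Lipschitz. Since $g=F\circ f$, we also have $\|g(a)-g(b)\|\le\operatorname{Lip}(F)\|f(a)-f(b)\|$ for all $a$ and $b$.
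\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
If $Y$ is not reflexive, then $T_\infty$ sub-Lipschitz embeds into $Y$ by Theorem \ref{t:B}(1). By Lemma \ref{l:lift}, it sub-Lipschitz embeds into $X$. Using Theorem \ref{t:B}(1) again, we conclude that $X$ is not reflexive. Item (2) follows in the same way from Theorem \ref{t:B}(2).
\end{proof}

In particular, neither $c_0$ nor James' space is a Lipschitz quotient of a reflexive space. Moreover, a Lipschitz quotient of a space with separable bidual again has a separable bidual, and so has the Radon--Nikod\'ym property.

We now recall the two notions used in Theorem \ref{t:C}(2). A map $Y\to X$ is a \emph{coarse Lipschitz embedding} if it satisfies \eqref{e:bilip} for all pairs at distance at least some fixed constant. A uniformly continuous map $F:X\to Y$ is a \emph{uniform quotient map} if for every $r>0$ there is $\delta>0$ such that $F(x+rB_X)\supset F(x)+\delta B_Y$ for all $x\in X$.

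\begin{proof}[Proof of Theorem \ref{t:C}(2)]
By Corollary \ref{c:BKL}, it is enough to show that if $H_\infty$ bi-Lipschitz embeds into $Y$, then it bi-Lipschitz embeds into $X$. In the case of a coarse Lipschitz embedding, compose it with a large multiple of the embedding of $H_\infty$.

Let now $F:X\to Y$ be a uniform quotient map, and let $\delta$ correspond to $r=1$. By subdividing segments, we get $F(x+nB_X)\supset F(x)+n\delta B_Y$ for all $n\in\N$. In the same way, there is $L>0$ with $\|F(x)-F(x')\|\le L\|x-x'\|+L$ for all $x,x'$. After rescaling, we have $g:H_\infty\to Y$ and $n\in\N$ such that
\[
2L\,d(a,b)\le\|g(a)-g(b)\|\le n\delta\,d(a,b).
\]
Lifting $g$ edge by edge gives an $n$-Lipschitz map $f:H_\infty\to X$ with $F\circ f=g$. For $a\ne b$, it satisfies $\|f(a)-f(b)\|\ge2d(a,b)-1\ge d(a,b)$.
\end{proof}

\subsection{Concluding remarks}
The proof of Theorem \ref{t:A} does not linearize the quotient map. It stabilizes a single vector $z\in X^{**}$, whereas a linear map would require infinitely many directions to be stabilized at the same place.

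\begin{question}
Is every Lipschitz quotient of a separable reflexive space $X$ isomorphic to a linear quotient of $X$?
\end{question}

The active pairs cannot be dispensed with in Theorem \ref{t:B}(1). Indeed, by Theorem \ref{t:B}(2), $T_\infty$ does not bi-Lipschitz embed into James' space. So the following problem is not settled here.

\begin{question}
Is there a metric space that bi-Lipschitz embeds into every non-reflexive Banach space and into no reflexive one?
\end{question}

\end{document}
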